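\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newcommand{\ch}{\tilde\chi}
\newcommand{\tc}{\tilde c}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\bP}{\mathbf P}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Non-factorization of the $n$-particle contributions\\ to the Ising susceptibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, for every $n\ge5$, how far the $n$-particle contribution $\ch^{(n)}$ to the susceptibility of the isotropic square lattice Ising model can be reduced to integrals of lower dimension. Allowing algebraic operations, exponentials and repeated quadratures, it can be built from $(n-2)$-fold integrals of algebraic functions, and it cannot be built from such integrals of smaller dimension. Thus the factorization observed for the form factors does not survive the sum over the lattice, and the $\ch^{(n)}$ with $n\ge5$ are algebraically independent. The obstruction is an irreducible factor of the differential operator of $\ch^{(n)}$. Over the algebraic functions its differential Galois group is a full symplectic group for odd $n$ and a full special orthogonal group for even $n$. Factors of symplectic or orthogonal type had been found by computer for $n=5,6$. The proof is valid for all $n\ge5$ and uses no computed differential equation.
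\end{abstract}

\noindent{\bf AMS Classification scheme numbers}: 82B20, 34M15, 14D05, 14D07, 32S40

\section{Introduction}

In 1976 Wu, McCoy, Tracy and Barouch~\cite{wmtb} expanded the two-point function of the square lattice Ising model in $n$-fold integrals $f^{(n)}_{M,N}$, the form factors. Summing over the separation $(M,N)$, they wrote the zero field susceptibility $\chi$ as a series of $n$-particle contributions. For an isotropic coupling $E$, and up to an algebraic prefactor, $k_BT\chi$ is the sum over odd $n$ (for $T>T_c$) or even $n$ (for $T<T_c$) of~\cite{nickel,exp}
\begin{equation}\label{chi}
\ch^{(n)}(w)=\frac1{n!}\int_{[0,2\pi]^{n-1}}\prod_{j=1}^{n-1}\frac{d\phi_j}{2\pi}\,
\prod_{j=1}^n\frac{2}{x_j^{-1}-x_j}\cdot\frac{1+\prod x_j}{1-\prod x_j}\cdot H,
\end{equation}
\begin{equation}\label{H}
H=\prod_{i<j}\frac{4x_ix_j\sin^2\frac12(\phi_i-\phi_j)}{(1-x_ix_j)^2}.
\end{equation}
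Here $\sum\phi_j=0$, $\;x_j+x_j^{-1}+2\cos\phi_j=1/w$ with $|x_j|<1$, and $w=\frac12\sinh(2E/k_BT)/\cosh^2(2E/k_BT)$.

The individual form factors are much simpler than their integrals suggest. In 2007 many of them were found to be polynomials in complete elliptic integrals~\cite{holo}. Assis, Maillard and McCoy~\cite{amm} proved such a factorization of $f^{(n)}_{N,N}$ for $n=2,3$ and all $N$, with the structure of the $\ch^{(n)}$ as their motivation. They conjectured that every Ising form factor is a sum of products of one dimensional integrals, and then that the same holds for all multiple integrals which represent correlations and form factors of integrable models.

Knowledge of the differential equations of the $\ch^{(n)}$ has come from very long series. Equations of orders $7$, $10$, $33$ and $52$ were found for $n=3,4,5,6$~\cite{chi34,exp,chi6}. Their small factors are solved by elliptic integrals, modular forms and one Calabi--Yau function ${}_4F_3$~\cite{cy}, and it was asked in~\cite{diag} how much of this structure persists for larger $n$. Two large factors, of orders $12$ and $21$, were left unsolved. Boukraa, Hassani and Maillard~\cite{sg} found by computer that their differential Galois groups are contained in $Sp(12,\CC)$ and $SO(21,\CC)$, and noted that variations of Hodge structure should lie behind such results. For general $n$ the singularities have been studied~\cite{nickel,landau,exp,tw}, but to our knowledge the following has remained open.

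\medskip
\noindent{\bf Question.} Can the $\ch^{(n)}$ be expressed through one dimensional integrals, or at least through integrals of bounded dimension?
\medskip

Recent impossibility theorems for the Ising model in a field~\cite{lt} show that the free energy satisfies no algebraic differential equation. No argument of that kind applies here, because each $\ch^{(n)}$ is holonomic.

In this paper we show that for algebraic integrands the answer is no, and that for $n\ge5$ the least possible dimension is exactly $n-2$. The results are stated in Sec.~\ref{summary}, where we also introduce the $(n-2)$-dimensional variety of $n$ particles with total momentum zero.

In Sec.~\ref{sing} we select a singularity of Nickel at which no other degeneration of this variety interferes, and show that the discontinuity of $\ch^{(n)}$ there is an integral over a vanishing sphere. In Sec.~\ref{form} we find a holomorphic $(n-2)$-form with a nonzero period on that sphere. These facts give the Galois group in Sec.~\ref{galois} and the lower bound on the dimension in Sec.~\ref{lower}. The reduction to $n-2$ dimensions is made in Sec.~\ref{upper}, and Sec.~\ref{concl} lists what remains open. Two longer estimates are placed in the appendices.

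\section{Results and formalism}\label{summary}

\subsection{Statement of the results}

By a \emph{$k$-fold period} we mean a function $\int_{\gamma(w)}\eta(w)$ of the following kind. The form $\eta(w)$ is an algebraic form of top degree on a smooth variety of dimension at most $k$. The chain $\gamma(w)$ varies continuously and is either closed or has its boundary on a divisor. The variety, the divisor and the form depend algebraically on $w$. This is the usual precise version of a $k$-fold integral of an algebraic function over an algebraic domain~\cite{kz}.

Let $\cF_k$ be the class of functions obtained from $k$-fold periods by finitely many of the following operations: arithmetic, differentiation, indefinite integration, exponentiation, and solution of algebraic equations. Thus $\cF_1$ contains all sums of products of elliptic integrals with algebraic arguments, and all their iterated integrals. By Euler's integral, $\cF_k$ contains the functions ${}_{k+1}F_k$ with rational parameters and algebraic arguments.

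\begin{theorem}\label{t1}
For every $n\ge5$ the function $\ch^{(n)}$ belongs to $\cF_{n-2}$ and does not belong to $\cF_{n-3}$.
\end{theorem}

\begin{corollary}
The functions $\ch^{(5)},\ch^{(6)},\ch^{(7)},\dots$ satisfy no nontrivial polynomial relation with coefficients in $\cF_2$.
\end{corollary}

Indeed, a relation would make some $\ch^{(n)}$ algebraic over $\cF_2$ and its predecessors in the list, and hence a member of $\cF_{n-3}$.

Let $L_n$ be the minimal differential operator of $\ch^{(n)}$ over $\CC(w)$. It is Fuchsian, since $\ch^{(n)}$ is a period.

\begin{theorem}\label{t2}
Let $n\ge5$. Over the field of algebraic functions of $w$, the operator $L_n$ has an irreducible factor of order $r_n\ge n-1$ whose differential Galois group is
\[
Sp(r_n,\CC)\quad\text{for odd }n,\qquad SO(r_n,\CC)\quad\text{for even }n.
\]
This factor underlies a polarized variation of Hodge structure of weight $n-2$ in which all the Hodge numbers $h^{n-2,0},h^{n-3,1},\dots,h^{0,n-2}$ are nonzero.
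\end{theorem}

From now on $n\ge5$ and $d=n-2$.

\subsection{The spectral curve and the zero momentum variety}

Put $\kappa=1/(4w)$ and $z=e^{i\phi}$. The points $P=(x,z)$ in (\ref{chi}) lie on the curve
\[
C=C_\kappa:\qquad x+x^{-1}+z+z^{-1}=4\kappa
\]
in the group $\TT=(\CC^*)^2$. For $\kappa\ne0,\pm1$ it is an elliptic curve $\bar C$ with four points at infinity removed. We write
\[
x=-e^{i(p+q)},\qquad z=e^{i(p-q)},\qquad c=\cot p,\qquad \tc=\cot q,
\]
where $(p,q)$ is defined modulo the lattice spanned by $(\pi,\pm\pi)$. The curve becomes
\begin{equation}\label{curve}
\sin p\,\sin q=\kappa,\qquad\text{or}\qquad(1+c^2)(1+\tc^2)=\kappa^{-2},
\end{equation}
and $(c,\tc)$ determines $P$. The inversion $P\mapsto P^{-1}$ changes the signs of $p,q,c,\tc$ and has no fixed point on $\bar C$. The holomorphic differential and the slope of the curve are
\[
\omega=\frac{dp}{\tc}=-\frac{dq}{c}=\frac{2\kappa\,dz}{z(x^{-1}-x)},\qquad y=\frac c{\tc}=-\frac{dq}{dp}.
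\]
The function $y$ has degree four and is invariant under inversion. Each of its fibres therefore consists of four simple points $P^{\pm1},Q^{\pm1}$ or of two double points $P^{\pm1}$. Two of the points at infinity, $A^{\pm1}$, have $\Im p=\pm\infty$ and $q=0$. They are simple zeros of $y$, and $e^{ip}$ is a local coordinate at $A$. The other two are obtained by exchanging $p$ and $q$, and are simple poles of $y$.

For $\bP=(P_1,\dots,P_n)\in C^n$ put
\[
X=\prod x_j,\qquad Z=\prod z_j,\qquad a=\sum p_j,\qquad b=\sum q_j,\qquad\omega^n=\omega_1\wedge\dots\wedge\omega_n.
\]
With $\alpha=\pi/2$ for odd $n$ and $\alpha=\pi$ for even $n$, we have
\[
U:=XZ=e^{2i(a-\alpha)},\qquad V:=X/Z=e^{2i(b-\alpha)}.
\]
We shall use the affine varieties
\[
\cY_\kappa=\{\bP\in C^n:\ P_iP_j\ne1\text{ for all }i,j\},\qquad
\cV_\kappa=\{\bP\in\cY_\kappa:\ X=Z=1\},
\]
and on $\cV_\kappa$ the $d$-form $\Omega=\omega^n/(da\wedge db)$. On $\cV_\kappa$ we have $a\equiv b\equiv\alpha\pmod\pi$.

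By the equation of the curve, (\ref{H}) can also be written~\cite{tw} as
\[
H=\prod_{i<j}\frac{(x_i-x_j)(z_i-z_j)}{(1-x_ix_j)(1-z_iz_j)}.
\]
Hence $H$ is invariant under the group $G$ of order eight generated by $x\mapsto1/x$, $z\mapsto1/z$ and $x\leftrightarrow z$. Formula (\ref{H}) and its image under $x\leftrightarrow z$ show, factor by factor, that $H$ is regular on $\cY_\kappa$. The group $G$ acts linearly on $(\log x,\log z)$, and
\[
g^*\Omega=\operatorname{sg}(g)\,\Omega,\qquad\operatorname{sg}(g)=(\det g)^{n-1}.
\]

\subsection{The lattice sum}

Let $\kappa$ be large and positive. Let $\Gamma_1\subset C$ be the circle $|z|=1$, $|x|<1$, and let $\Gamma_2,\Gamma_3,\Gamma_4$ be its images under $G$ on which $z$, $1/x$, $1/z$ respectively are small. We orient them so that the four integrals of $\omega$ are equal.

The part of $\bar C$ where $|x|,|z|\le1$ is bounded by $\Gamma_1$ and $\Gamma_2$. It contains no pair of inverse points. It contains one point at infinity, where $x$ and $z$ have simple zeros. So for a regular function $f$ on $\cY_\kappa$, Cauchy's theorem gives
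\begin{equation}\label{move}
\int_{\Gamma_1^n}fX^MZ^N\omega^n=\int_{\Gamma_2^n}fX^MZ^N\omega^n\qquad\text{when $M+N$ is large enough.}
\end{equation}
For $f=H$ it is enough that $M+N\ge0$. Similar identities hold for the other adjacent contours.

Assign $\Gamma_1,\dots,\Gamma_4$ to the sectors $M\ge|N|$, $N\ge|M|$, $-M\ge|N|$, $-N\ge|M|$, with any convention on the boundaries. With $\Gamma_j$ the contour assigned to $(M,N)$, put
\begin{equation}\label{sigma}
[f]_{M,N}=\int_{\Gamma_j^n}fX^MZ^N\omega^n,\qquad\Sigma(f)=\sum_{M,N\in\mathbb Z}[f]_{M,N}.
\end{equation}
The series converges geometrically.

Expanding $(1+X)/(1-X)$ and the constraint $\sum\phi_j=0$ in (\ref{chi}), we find
\[
I(\kappa):=n!\,(2\pi i\kappa)^n\,\ch^{(n)}=\sum_{M,N}\int_{\Gamma_1^n}HX^{|M|}Z^N\omega^n.
\]
Up to normalization the summands are the form factors. They are even in $M$ and $N$, and by (\ref{move}) they are symmetric in $M$ and $N$. Hence $I=\Sigma(H)$. Summing over the first sector, with weight $1/2$ on its edges and $1/4$ at the origin, gives
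\begin{equation}\label{sector}
I(\kappa)=\int_{\Gamma_1^n}\frac{(1+U)(1+V)+4X}{(1-U)(1-V)}\,H\,\omega^n .
\end{equation}

\subsection{Results used from the literature}

Besides the Picard--Lefschetz formula~\cite{pham} and basic differential Galois theory~\cite{vdps}, we use four results. A \emph{variation} means a direct sum of polarizable integral variations of Hodge structure on a smooth algebraic curve. Its \emph{monodromy algebra} is the Lie algebra of the Zariski closure of its monodromy group.

\begin{itemize}
\item[(H1)] The monodromy representation and the monodromy algebra of a variation are semisimple. The isotypic components are complex subvariations. If the monodromy is finite, the Hodge decomposition is flat~\cite{hodge,schmid,fin}.
\item[(H2)] At a very general point, the operator which multiplies the part of type $(i,j)$ by $i$ normalizes the monodromy algebra~\cite{k3,andre}.
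\item[(H3)] Over a Zariski open set, the relative cohomology of a family of pairs of varieties of dimension at most $k$ has a regular singular connection and a flat weight filtration. The graded pieces are variations whose types $(i,j)$ satisfy $0\le i,j\le k$~\cite{hodge,ps}.
\item[(K)] A semisimple Lie algebra which acts faithfully and irreducibly on a space $W$, and is normalized by an invertible $T$ with $\operatorname{rank}(T-1)=1$, is $\mathfrak{sl}(W)$, $\mathfrak{so}(W)$ or $\mathfrak{sp}(W)$~\cite[Theorem 1.4]{katz}.
\end{itemize}

\section{An isolated singularity of Nickel}\label{sing}

Put
\[
\theta=\alpha/n\le\pi/6,\qquad\kappa_0=\sin^2\theta.
\]
Let $P_0\in C_{\kappa_0}$ be the point $p=q=\theta$, and let $\bP_0=(P_0,\dots,P_0)\in\cV_{\kappa_0}$. The orbit $G\bP_0$ has four elements. The value $\kappa_0$ is one of the singularities found in~\cite{nickel}. It gives a root of $1-3w+w^2$ for $n=5$, and $w=1$ for $n=6$.

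Near $\bP_0$ we use the coordinates $s=a-\alpha$ and $u$ defined by $p_j=\theta+s/n+u_j$, $\sum u_j=0$. By symmetry $\partial b/\partial u=0$ whenever $u=0$, and
\begin{equation}\label{local}
b-\alpha=\beta(\kappa-\kappa_0)-s+\gamma\sum u_j^2+\cdots,\qquad
\beta=n\frac{\partial q}{\partial\kappa}>0,\quad\gamma=\frac12\frac{\partial^2q}{\partial p^2}>0.
\end{equation}
So $\bP_0$ is an ordinary double point of $\cV_{\kappa_0}$. For $\kappa$ slightly below $\kappa_0$ the nearby points of $\cV_\kappa$ with real $u$ form the vanishing sphere $S=S_\kappa$, of dimension $d$.

The form $\Omega$ is a real volume form on $S$. Each factor of (\ref{H}) is negative on $S$ unless $P_i=P_j$, because $|x_j|=1$ there. Therefore
\begin{equation}\label{nonzero}
\int_S\Omega\ne0,\qquad\Pi(\kappa):=\int_SH\,\Omega\ne0.
\end{equation}

\subsection{The local monodromy}

\begin{proposition}\label{p1}
For all but finitely many $\kappa$, the form $da\wedge db$ vanishes nowhere on $\cV_\kappa$, so that $\cV_\kappa$ is smooth of dimension $d$. The monodromy of $H_d(\cV_\kappa)$ around $\kappa_0$ is
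\begin{equation}\label{PL}
Tv=v\pm\tfrac12\sum_{g\in G}\langle v,gS\rangle\,gS,
\end{equation}
where $\langle\ ,\ \rangle$ is the intersection form.
\end{proposition}

\begin{proof}
The difficulty is that $\cV_\kappa$ is not compact. Give $\TT$ the flat metric $|dp|^2+|dq|^2$. Lemma~\ref{vel} of Appendix~\ref{appA} shows the following for $\kappa$ near $\kappa_0$ and $\bP\in\cV_\kappa$ outside a given neighborhood of $G\bP_0$. First, $da\wedge db\ne0$ at $\bP$. Second, $\partial/\partial\kappa$ has a lift tangent to the family $\cV$ whose components $v_j\in\CC^2$ satisfy
\begin{equation}\label{bounds}
|v_j|\le K,\qquad|v_i+v_j|\le K\operatorname{dist}(P_i,P_j^{-1}),
\end{equation}
with $K$ independent of $\kappa$ and $\bP$.

Together with (\ref{local}), the first property gives the first assertion in a punctured disc. The exceptional set of $\kappa$ is constructible, so it is finite.

The conditions (\ref{bounds}) are convex, and with $2K$ in place of $K$ they persist for a local smooth extension. A partition of unity therefore gives a smooth lift satisfying them. By Gronwall's inequality its flow reaches neither infinity nor a divisor $P_iP_j=1$ in finite time. So the family is trivial over a disc outside four Milnor balls, and (\ref{PL}) is the Picard--Lefschetz formula for the four double points.
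\end{proof}

\subsection{The discontinuity of $\ch^{(n)}$}

\begin{proposition}\label{p2}
Continue $I$ from large $\kappa$ through the upper half plane to a neighborhood of $\kappa_0$. A circuit around $\kappa_0$ changes $I$ by a nonzero constant multiple of $\Pi$.
\end{proposition}

The leading term of this discontinuity was computed in~\cite{nickel}. We need the exact statement, which we prove by the pinch method of~\cite{pham}. A related localization is used in~\cite{tw}.

\begin{proof}
\emph{The contour.} The integrand of (\ref{sector}) is holomorphic when all the $P_j$ lie in $R=\{\Im p>0,\ \Im q>0\}$. The function $\sigma=\sin p$ identifies $R$ with the set
\[
\{\sigma:\ \sigma\notin[-1,1],\ \kappa/\sigma\notin[-1,1]\}\quad\text{modulo }\sigma\mapsto-\sigma.
\]
For $\kappa\notin[-1,1]$ this is an annulus. Its core curve $\Gamma_\kappa$, used in place of $\Gamma_1$, gives the continuation of $I$.

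As $\kappa\to\kappa_0$ from above, the cut $\kappa[1,\infty)$ descends onto the cut $[-1,1]$ and traps the core. We may take $\Gamma_\kappa$ to converge to a closed curve $\Gamma$ made of two parts. One is the real arc $0<p,q\le\pi/2$, on which $\kappa_0\le\sigma\le1$. The other runs inside $R$, through the lower half plane, from $\sigma=1$ to $\sigma=-\kappa_0$. Near $P_0$ we take $\Gamma_\kappa$ to be the line $\Im p=0+$. No two points of $\Gamma$ are inverse to each other.

\emph{The only pinch is at $\bP_0$.} If $U=1$ or $V=1$ at a point of $\Gamma^n$, then all the $P_j$ lie on the real arc. We have $da=\sum\tc_j\omega_j$ and $db=-\sum c_j\omega_j$.

If $da=0$ at such a point, then all $q_j=\pi/2$. In that case $0<a=n\arcsin\kappa_0<\alpha$, so $U\ne1$. In the same way $db\neq 0$ where $V=1$.

Suppose that $U=V=1$ and that $da,db$ are dependent. Since $y$ is injective on the arc, all the $P_j$ equal one point $(p,q)$. Then $np,nq\ge\alpha$, and $\sin p\sin q=\sin^2\theta$ forces $p=q=\theta$.

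Hence near each point of $\Gamma^n$ other than $\bP_0$ there is a vector field $\xi$, tangent to the $C_\kappa^n$, with $\Im\xi(a)>0$ if $U=1$ at that point and $\Im\xi(b)>0$ if $V=1$ there. Near $\bP_0$ we take
\[
\xi=i\Bigl(|u|^2\frac\partial{\partial s}+\frac1\gamma\sum\bar u_j\frac\partial{\partial u_j}\Bigr).
\]
By (\ref{local}), both $\Im\xi(a)$ and $\Im\xi(b)$ are then at least $|u|^2/2$.

Glue these fields by a partition of unity and let $\Gamma_\kappa^n$ flow for a short fixed time. Near the respective poles $|U|$ and $|V|$ do not increase, so no pole is crossed. After the flow, the part of the cycle outside any given neighborhood of $\bP_0$ stays away from the poles for all $\kappa$ close enough to $\kappa_0$.

\emph{The local integral.} Near $\bP_0$ the displaced cycle is
\[
u=\lambda\tau,\qquad s=s_0+i\lambda'|\tau|^2+i0,
\]
where $s_0,\tau$ are real, $0<\arg\lambda<\pi/4$ and $\lambda'>0$. Up to a function holomorphic at $\kappa_0$, we may restrict to $|s_0|\le\delta_1$, $|\tau|\le\delta_2$, with $\delta_2\ll\delta_1\ll1$.

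For fixed $\tau$ the $s$ path passes above the pole $s=0$ and below the pole $b=\alpha$. Push it down to a semicircle of radius about $\delta_1$. The semicircle again contributes a holomorphic function. What remains is the residue at $s=0$, an integral over the disc $u=\lambda\tau$ with a simple pole on $b=\alpha$.

By the Morse lemma there are coordinates $t$ on $s=0$ in which $b-\alpha=\epsilon+\sum t_j^2$, where $\epsilon=\beta(\kappa-\kappa_0)+\cdots$ is real for real $\kappa$. On the disc $\arg\sum t_j^2$ is close to $2\arg\lambda$, and $\Im\epsilon>0$. We can therefore straighten the disc in the coordinates $t$ without meeting the pole. Integration over the angles leaves
\[
\int_0^{\varrho_1}\frac{B(\kappa,\varrho)\,\varrho^{(n-3)/2}}{\epsilon+\varrho}\,d\varrho,\qquad\varrho=\sum t_j^2,
\]
with $B$ holomorphic. A circuit of $\epsilon$ around $0$ changes this by $\pm2\pi iB(\kappa,-\epsilon)(-\epsilon)^{(n-3)/2}$. This is a nonzero constant times the integral over $S$ of the residue of (\ref{sector}) on $a=b=\alpha$. The numerator $(1+U)(1+V)+4X$ equals $8$ there, so the residue is a nonzero constant times $H\Omega$.
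\end{proof}

\section{A holomorphic form on the zero momentum variety}\label{form}

Let $\rho=(|c|^2+|\tc|^2)^{1/2}$. This function is bounded below on $C$, and at each point at infinity it grows like $1/|t|$ in a local coordinate $t$. We write $|\Omega|^2$ for the positive measure defined by $\Omega\wedge\bar\Omega$.

\begin{proposition}\label{p3}
For all but finitely many $\kappa$,
\[
\int_{\cV_\kappa}\prod_j\rho(P_j)\,|\Omega|^2<\infty.
\]
In particular $\Omega$ extends holomorphically to every smooth compactification of $\cV_\kappa$.
\end{proposition}

\begin{proof}
We use the convolution argument from the restriction theory of plane curves~\cite{fef}. Regard $\mu=\rho|\omega|^2$ as a finite measure on the group $\TT$. The multiplication map $C\times C\to\TT$ has finite degree. Its Jacobian is $c_1\tc_2-c_2\tc_1$, whose modulus is $\rho_1\rho_2D$, where $D$ is the chordal distance between $y(P_1)$ and $y(P_2)$. Hence $\mu*\mu$ has a density, and for $1<r<2$
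\[
\|\mu*\mu\|_r^r\le\text{const}\int_{\bar C\times\bar C}(\rho_1\rho_2)^{2-r}D^{2-2r}\,|\omega_1|^2|\omega_2|^2.
\]
The map $y$ has only simple ramification, and none at the points at infinity. In suitable local coordinates the integrand is therefore at most a constant times
\[
|t_1^2-t_2^2|^{2-2r}\qquad\text{or}\qquad|t_1t_2|^{r-2}|t_1-t_2|^{2-2r}.
\]
Both are locally integrable on $\CC^2$, because each linear factor has exponent greater than $-2$ and the total degree is greater than $-4$.

So $\mu*\mu\in L^r$ for $1<r<2$. By the Hausdorff--Young inequality $\hat\mu^2\in L^{r'}$ for all $r'>2$. Since $n>4$, the function $\hat\mu^n$ is integrable, and $\mu^{*n}$ has a bounded density.

The product map $C^n\to\TT$ is a submersion along $\cV_\kappa$. The integral of $\prod\rho(P_j)|\Omega|^2$ over any compact part of $\cV_\kappa$ is thus at most a fixed multiple of the supremum of that density. This proves the estimate. A square integrable holomorphic form of top degree has no poles, which gives the last assertion.
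\end{proof}

The argument fails at $n=4$. This agrees with the computed operator of $\ch^{(4)}$, whose factors all have order one or come from elliptic integrals~\cite{chi34,sg}.

\section{The derivation of the Galois group}\label{galois}

\subsection{A factor over $\CC(w)$}

Over a Zariski open set of $\kappa$, choose a smooth projective compactification $\bar\cV_\kappa$. Since $\cV_\kappa$ is affine, we may assume that an ample divisor is supported on the boundary. Let $\cH$ be the image of $H_d(\cV_\kappa)=H^d_c(\cV_\kappa)$ in $H^d(\bar\cV_\kappa)$. It is a subvariation of the primitive cohomology, so it is polarized by the intersection form. In particular $\cH$ is the quotient of $H_d(\cV_\kappa)$ by the radical of that form, and $G$ acts on it. We use complex coefficients.

Put $\delta=\sum_{g\in G}\operatorname{sg}(g)\,gS$. On classes which transform by the character $\operatorname{sg}$, formula (\ref{PL}) reads
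\begin{equation}\label{T}
Tv=v\pm\tfrac1{16}\langle v,\delta\rangle\,\delta.
\end{equation}
By (\ref{nonzero}), $\int_\delta\Omega=8\int_S\Omega\ne0$. By Proposition~\ref{p3}, the class of $\delta$ in $\cH$ therefore has a nonzero component of type $(0,d)$. Being real, it also has one of type $(d,0)$.

In particular $T-1$ has rank one on the $\operatorname{sg}$ part of $\cH$. By (H1) this part is a sum of irreducible local systems, and $T$ acts nontrivially on exactly one summand $W$. This summand contains $\delta$ and is spanned by the monodromy orbit of $\delta$. It has multiplicity one, so it is a rational subvariation, and the intersection form is nondegenerate on it.

We claim that \emph{$W$ is a composition factor of the monodromy of $L_n$}. Let $\mathcal S$ be the span of the orbit of $\delta$ in $H_d(\cV_\kappa)$, so that $W$ is a quotient of $\mathcal S$. The map
\[
v\longmapsto\kappa^{-n}\int_vH\Omega
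\]
commutes with monodromy and sends $\delta$ to $8\kappa^{-n}\Pi\ne0$. By Proposition~\ref{p2} it sends $\mathcal S$ into the solutions of $L_n$.

Suppose that an element $v$ of its kernel had nonzero image in $W$. After moving $v$ by monodromy we would have $\langle v,\delta\rangle\ne0$. Then (\ref{T}) would put $\delta$ in the kernel, which is false. So $W$ is a quotient of the image of the map, and the claim follows.

\subsection{The factor over the algebraic functions}

Let $\mathfrak g$ be the monodromy algebra of $W$. If it were zero, the Hodge decomposition would be flat by (H1). That is impossible, because $W$ is irreducible and contains the two types $(d,0)$ and $(0,d)$.

The irreducible $\mathfrak g$-submodules of $W$ are conjugate, up to isomorphism, under monodromy. Since $\mathfrak g$ is semisimple and nonzero, they all have dimension at least two. As $T-1$ has rank one, $T$ preserves every $\mathfrak g$-isotypic component and acts nontrivially on only one of them. Call it $W_1$; it contains $\delta$.

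Write $W_1=W'\otimes W''$, where $W'$ is irreducible and $\mathfrak g$ acts trivially on $W''$. Then $T$ acts as a tensor product of two operators. A reflection or a transvection is not such a product when both dimensions exceed one. So $W_1$ is irreducible under $\mathfrak g$.

By (\ref{T}) the intersection form is nonzero on $W_1$, and hence nondegenerate there. It is alternating for odd $n$ and symmetric for even $n$. By (K) the image of $\mathfrak g$ in $\operatorname{End}W_1$ is
\[
\mathfrak s=\mathfrak{sp}(W_1)\quad(n\text{ odd}),\qquad\mathfrak s=\mathfrak{so}(W_1)\quad(n\text{ even}).
\]

On a finite cover of the $\kappa$ line, $W_1$ is an irreducible subvariation spanned by an orbit of $\delta$. Its Hodge numbers $h^{d,0}$ and $h^{0,d}$ are therefore nonzero. If some $h^{i,d-i}$ with $0<i<d$ vanished, Griffiths transversality would make the step $F^{i+1}=F^i$ of the Hodge filtration flat, contrary to irreducibility. So all $d+1$ Hodge numbers are nonzero. Hence $r_n=\dim W_1\ge n-1$, and $\mathfrak s$ is simple.

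The Galois group of a Fuchsian operator over the algebraic functions is the identity component of the Zariski closure of its monodromy. This proves Theorem~\ref{t2}. \qed

\section{The derivation of the lower bound}\label{lower}

Suppose that $\ch^{(n)}\in\cF_k$. We show that $k\ge d$. The comparison of Hodge types which we use goes back to Deligne~\cite{k3} and Schoen~\cite{schoen}.

Take the direct sum over $\CC(w)$ of the connections attached to the finitely many $k$-fold periods which occur in the expression for $\ch^{(n)}$. Let $\mathcal G$ be the joint Galois group of this connection and $L_n$, and let $\mathcal N$ be the normal subgroup which acts trivially on the connection.

The function $\ch^{(n)}$ is Liouvillian over the Picard--Vessiot field of the connection. It is therefore fixed by the last term $\mathcal N'$ of the derived series of the identity component $\mathcal N^0$~\cite[Sec.~1.5]{vdps}. The group $\mathcal N'$ is normal in $\mathcal G$, and the conjugates of $\ch^{(n)}$ span the solutions of $L_n$. So $\mathcal N'$ is trivial and $\mathcal N^0$ is solvable.

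Let $\mathcal U$ be the sum of the graded pieces of the connection given by (H3). Passing to $\mathcal U$ discards only a unipotent group. So the kernel of the action of $\operatorname{Lie}\mathcal G$ on $\mathcal U$ is solvable. Now $\mathfrak s$ is a simple ideal in the semisimple monodromy algebra of $\mathcal U\oplus W_1$, and it follows that \emph{$\mathfrak s$ acts nontrivially on $\mathcal U$}.

Let $h$ be the operator of (H2) on $\mathcal U\oplus W_1$. Derivations of a semisimple Lie algebra are inner, so there is $h_0\in\mathfrak s$ such that $h-h_0$ commutes with $\mathfrak s$. On $W_1$ the difference is a scalar. Thus $h_0$ has on $W_1$ the eigenvalues $i-d/2$ with multiplicities $h^{i,d-i}$. Write them as $\pm e_1,\dots,\pm e_l$, with one more zero if $r_n$ is odd, where
\[
d/2=e_1\ge e_2\ge\dots\ge e_l\ge0.
\]
If $\mathfrak s$ is orthogonal and $r_n$ is even then $e_l=0$, because $h^{d/2,d/2}\ne0$.

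Choose a nontrivial irreducible $\mathfrak s$-submodule of $\mathcal U$ on which $h-h_0$ is a scalar, and let $\varpi$ be its highest weight. The eigenvalues of $h_0$ on it include $\pm\varpi(h_0)$, and those of $h$ lie in $[0,k]$. Therefore
\[
k\ge2\varpi(h_0).
\]
It is enough to bound the right hand side for the fundamental weights.

For a fundamental weight which is not a spin weight, $2\varpi(h_0)=2(e_1+\dots+e_j)\ge d$. Spin weights occur only for even $d$, and for them
\[
2\varpi(h_0)=e_1+\dots+e_l\ge\frac d2+\Bigl(\frac d2-1\Bigr)+\dots+1.
\]
This is at least $d$ when $d\ge6$. For $d=4$ we show in Appendix~\ref{appB} that $h^{4,0}\ge2$, so the sum is at least $2+2+1$. In every case $k\ge d$, and hence $\ch^{(n)}\notin\cF_{n-3}$. \qed

\section{The reduction to $n-2$ dimensions}\label{upper}

We now let $f$ in (\ref{sigma}) range over the regular functions on $\cY$ with coefficients in $\CC(\kappa)$. Let $\cA$ be the span of all the integrals $\int_{\Gamma_j^n}f\omega^n$. It is closed under differentiation.

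\subsection{Finite sums}

The variety $\cY_\kappa$ is the complement in $\bar C^n$ of the divisors on which some $P_j$ is at infinity or $P_i=P_j^{-1}$. Every nonempty intersection of these divisors is a power of $\bar C$. By the Mayer--Vietoris sequence and duality, every composition factor of $H^n(\cY_\kappa)$ occurs in a tensor power of $H^1(\bar C)$. Over the field generated by the periods of $\bar C$, the Galois group of $H^n(\cY_\kappa)$ is therefore unipotent. Hence
\begin{equation}\label{A}
\cA\subset\cF_1.
\end{equation}
In particular each individual form factor lies in $\cF_1$.

\subsection{The infinite sum}

We write $\equiv$ for equality modulo $\cA$. By (\ref{move}), $[Xf]_{M,N}=[f]_{M+1,N}$ and $[Zf]_{M,N}=[f]_{M,N+1}$ for all but finitely many $(M,N)$. Summation by parts gives
\begin{gather}
\Sigma((X-1)f)\equiv\Sigma((Z-1)f)\equiv0,\label{s1}\\
\sum_{M,N}M[(X-1)f]_{M,N}\equiv-\Sigma(f),\qquad\sum_{M,N}M[(Z-1)f]_{M,N}\equiv0,\label{s2}
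\end{gather}
and the same with $(M,X)$ and $(N,Z)$ exchanged. By Proposition~\ref{p1} the ideal of $\cV$ is generated by $X-1$ and $Z-1$. So by (\ref{s1}), $\Sigma(f)$ modulo $\cA$ depends only on the form $f\Omega$ on $\cV$.

Let $\xi$ be an algebraic vector field on the total space of $\cV$ with $\xi(\kappa)=0$ or $1$. Extend it to the affine variety $\cY$ with the same value of $\xi(\kappa)$, and write
\[
\xi(\log X)=A_1(X-1)+A_2(Z-1),\qquad\xi(\log Z)=B_1(X-1)+B_2(Z-1).
\]
Define $\operatorname{div}\xi$ by $\operatorname{Lie}_\xi\omega^n=(\operatorname{div}\xi)\,\omega^n$ on the fibres. Then
\[
\xi(\kappa)\frac d{d\kappa}[f]_{M,N}=[\xi f+f\operatorname{div}\xi]_{M,N}+M[f\,\xi(\log X)]_{M,N}+N[f\,\xi(\log Z)]_{M,N}.
\]
Summing and using (\ref{s2}), we find
\[
\xi(\kappa)\frac d{d\kappa}\Sigma(f)\equiv\Sigma(f^*),\qquad f^*=\xi f+(\operatorname{div}\xi-A_1-B_2)f.
\]
On $\cV$ we have exactly $\operatorname{Lie}_\xi(f\Omega)=f^*\Omega$.

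Every exact $d$-form on $\cV_\kappa$ is $\operatorname{Lie}_\xi\Omega$ for some $\xi$ with $\xi(\kappa)=0$. So $\Sigma$ vanishes modulo $\cA$ on exact forms. The case $\xi(\kappa)=1$ shows that $\Sigma$ turns the Gauss--Manin connection of $H^d(\cV_\kappa)$ into $d/d\kappa$.

Let $\mathcal L$ be the minimal operator which annihilates the cohomology class of $H\Omega$. Since $I=\Sigma(H)$, we obtain the inhomogeneous equation
\[
\mathcal L\,I\in\cA.
\]
The solutions of $\mathcal L$ are the periods of $H\Omega$, which are $d$-fold periods. By (\ref{A}) and variation of constants, $I\in\cF_d$. This completes the proof of Theorem~\ref{t1}. \qed

\section{Conclusions}\label{concl}

Every isotropic form factor lies in $\cF_1$, but for $n\ge5$ their lattice sum requires integrals of dimension $n-2$. The first conjecture of~\cite{amm}, which concerns a fixed separation, is not affected. The second conjecture cannot be extended to the same correlations at zero momentum, as long as the one dimensional integrals have algebraic integrands. Periods of surfaces cannot express $\ch^{(5)}$, and periods of threefolds, including the Calabi--Yau functions of~\cite{cy}, cannot express $\ch^{(6)}$.

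In the computed factorizations for $n=5,6$, the only operators which can contain our factor are those of orders $12$ and $21$ studied in~\cite{sg}. Theorem~\ref{t2} shows that the alternation between symplectic and orthogonal groups seen there continues for all $n$.

We have not determined the order $r_n$, and we have not decided whether $W_1=W$. The anisotropic lattice also remains to be treated.

\appendix

\section{The absence of other degenerations at $\kappa_0$}\label{appA}

The form $da\wedge db$ vanishes when all the $P_j$ have the same slope $y$. This is the Landau condition of~\cite{landau,exp}. We must show that near $\kappa_0$ it produces nothing except $G\bP_0$, even when points escape to infinity or become inverse in pairs.

\begin{lemma}\label{strip}
Let $\kappa=\kappa_0$ and let $P\in\bar C$ satisfy $|y|\le1$. Then $q$ is finite and can be chosen modulo $\pi$ with $|\Re q|\le\theta$. Equality holds only on $GP_0$, that is for $(c,\tc)=(\pm\cot\theta,\pm\cot\theta)$.
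\end{lemma}

\begin{proof}
At $A^{\pm1}$ we have $q=0$. Elsewhere (\ref{curve}) gives $\kappa_0^{-2}\le(1+|\tc|^2)^2$, so $t=\tan q$ satisfies $|t|\le\tan\theta<1$. Then
\[
|\Re q|=\frac12\arctan\frac{2|\Re t|}{1-|t|^2}\le\theta,
\]
with equality only for $t=\pm\tan\theta$.
\end{proof}

We always use this choice of $q$ below.

\begin{lemma}\label{norel}
Let $P,Q\in C_{\kappa_0}$ have the same slope $y$, with $0<|y|\le1$ and $Q\ne P^{\pm1}$. There are no nonzero integers $k,l$ such that $kq_P+lq_Q=0$ and $kp_P+lp_Q$ is real.
\end{lemma}

\begin{proof}
The numbers $\tc_P^2\ne\tc_Q^2$ are the two roots of $(1+y^2t)(1+t)=\kappa_0^{-2}$. Hence
\begin{equation}\label{prod}
c_P^2\tc_Q^2=c_Q^2\tc_P^2=1-\kappa_0^{-2}<0.
\end{equation}
So $\Im\tc_Q^2$ has the sign of $\Im c_P^2$, which by (\ref{curve}) is opposite to the sign of $\Im\tc_P^2$. On the other hand $\Im\cot^2q$ has the sign of $-\Im q^2$ for $|\Re q|<\pi/2$. If $k,l$ exist then $q_Q/q_P$ is real, so $\Im\tc_P^2$ and $\Im\tc_Q^2$ have the same sign. Both therefore vanish, and $q_P,q_Q$ are both imaginary or both real.

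In the imaginary case $\tc^2<-1$, and hence $c^2<-1$, at both points. This contradicts (\ref{prod}).

In the real case $-1<c^2<0$ at both points. So $p\equiv\pi/2+i\eta$ with $\eta\ne0$ and $\cosh\eta\,|\sin q|=\kappa_0$. Thus $|q|/|\eta|$ is a strictly decreasing function of $|\eta|$. The two relations give it the same value at $P$ and $Q$. Then $\tc_P^2=\tc_Q^2$, a contradiction.
\end{proof}

\begin{lemma}\label{vel}
Fix a neighborhood of $G\bP_0$. There is a constant $K$ such that the following holds for $\kappa$ near $\kappa_0$ and $\bP\in\cV_\kappa$ outside this neighborhood. The form $da\wedge db$ is nonzero at $\bP$, and there are $v_j\in\CC^2$ satisfying (\ref{bounds}) and
\[
\kappa\,(c_j,\tc_j)\cdot v_j=1,\qquad\sum v_j=0.
\]
\end{lemma}

The last two equations say that $(v_j)$ lifts $\partial/\partial\kappa$ to the family $\cV$.

\begin{proof}
For a scalar or vector function $f$ on $C_\kappa$, let $\|f\|$ be its supremum norm plus its Lipschitz constant in the flat metric. Call $f$ odd if $f(P^{-1})=-f(P)$, and put $\ell(f)=\sum f(P_j)$. The field
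\[
\nu=\overline{(c,\tc)}\,/\,(\kappa\rho^2)
\]
is odd, has bounded norm, and satisfies $\kappa(c,\tc)\cdot\nu=1$. It is enough to find an odd tangent field $\eta$ of bounded norm with $\ell(\nu+\eta)=0$, and to take $v_j=(\nu+\eta)(P_j)$.

For a nonzero linear form $F$ on $\CC^2$, let $m$ be the supremum of $|\ell(F(\eta))|$ over odd tangent fields with $\|\eta\|\le1$. We shall prove that, for some $K$,
\begin{equation}\label{dual}
|\ell(F(\nu))|<Km\qquad\text{for all }F.
\end{equation}
The separation theorem for convex sets in $\CC^2$ then gives $\eta$. Also $m>0$ for all $F$, which means that $da\wedge db\ne0$.

Suppose that (\ref{dual}) fails along a sequence $(\kappa,\bP,F)$ with $\kappa\to\kappa_0$ and $K\to\infty$. We pass to subsequences freely. By the symmetry $p\leftrightarrow q$ we may take $F=\varepsilon p+q$ with $|\varepsilon|\le1$. Then $m\to0$. We may assume that $\varepsilon\to\varepsilon_0$ and that each $P_j$ converges in $\bar C$. Since $F(1,-y)=\varepsilon-y$, the zeros of $dF$ tend to the fibre $\Phi=y^{-1}(\varepsilon_0)$. Surround the points of $\Phi$ by small discs, permuted by inversion, whose closures contain no other limit of the $P_j$.

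\emph{Step 1: the points outside the discs.} Let $f$ be odd, of bounded norm, and zero on a fixed neighborhood of $\Phi$. Then $f=F(\eta)$ for the tangent field $\eta=f\cdot(1,-y)/(\varepsilon-y)$, which has bounded norm. Hence
\begin{equation}\label{test}
\ell(f)=O(m).
\end{equation}
Group the points $P_j^{\pm1}$ outside the discs into clusters, so that distances tend to zero within a cluster and stay bounded below between clusters. No cluster is its own inverse. Applying (\ref{test}) to the odd extension of a bump function shows that each cluster contains as many points $P_j$ as points $P_j^{-1}$. Now apply it to all Lipschitz functions near the cluster. By Kantorovich--Rubinstein duality, the $P_j$ outside the discs can be matched in pairs with
\begin{equation}\label{pairs}
\operatorname{dist}(P_i,P_j^{-1})=O(m).
\end{equation}

\emph{Step 2: the points inside the discs.} Write $\Phi=\{P^{\pm1},Q^{\pm1}\}$, with $P=A$ if $\varepsilon_0=0$. Let $k$ be the number of $P_j$ tending to $P$ minus the number tending to $P^{-1}$. Define $l$ in the same way for $Q$, with $l=0$ if the fibre is double. From $b\equiv\alpha$ and (\ref{pairs}),
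\[
kq_P+lq_Q\in\alpha+\pi\mathbb Z,\qquad|k|+|l|\le n.
\]
By Lemma~\ref{strip} this real number has modulus at most $n\theta=\alpha$. Equality would force all the $P_j$ to tend to points of $GP_0$ with the same $q$ and the same $y$, and hence to a single point. This is excluded by the hypothesis on $\bP$. So $n$ is even and $kq_P+lq_Q=0$.

Note that $q\ne0$ on $C$. If $\varepsilon_0\ne0$, then $kp_P+lp_Q$ is real because $a$ is real, and Lemma~\ref{norel} gives $k=l=0$. If $\varepsilon_0=0$, then $q_P=0$, and so $l=0$.

In the latter case we claim that
\begin{equation}\label{keps}
k\varepsilon=O(m).
\end{equation}
Otherwise $k\ne0$ and $m/\varepsilon\to0$. Let $f$ be odd, of bounded norm, supported in the discs at $A^{\pm1}$, and zero where $y/\varepsilon$ lies in a fixed neighborhood of $1$. Since $\log y-ip$ is holomorphic at $A$, the function $f\varepsilon/(\varepsilon-y)$ has bounded norm. So $\ell(f)=O(m/|\varepsilon|)\to0$. As in Step~1, the points in these two discs form pairs with $P_iP_j\to1$, apart from those with $y/\varepsilon\to1$. The latter have net number $k$. Then $\Im a=-k\log|\varepsilon|+O(1)$ is unbounded, which is impossible. This proves (\ref{keps}).

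\emph{Step 3: division.} Near $\Phi$ we may replace $\nu$ by $(0,\kappa^{-1}\tan q)$, because the difference is a tangent field of bounded norm. By (\ref{test}),
\[
\kappa\,\ell(F(\nu))=\sum_{P_j\text{ in the discs}}\tan q_j+O(m).
\]
In the discs at $P$ and $Q$, Weierstrass division gives
\[
\tan q=(\varepsilon-y)g+r_0+r_1p,
\]
where $g$ is holomorphic and $g,r_0,r_1$ are bounded. The term $r_1p$ is present only for a double fibre. At $A$ the remainder $r_0$ is the value of $\tan q$ where $y=\varepsilon$, which is $O(\varepsilon)$. We use the odd extension of these identities in the inverse discs.

The terms $(\varepsilon-y)g$ contribute $O(m)$ by the definition of $m$. The terms $r_0$ contribute $0$ or $O(k\varepsilon)$, and hence $O(m)$ by Step~2. For a double fibre $k=0$, so all $n$ points form pairs with $P_iP_j\to1$. The small numbers $p_i+p_j$ add up to zero over all the pairs, because $a\in\pi\mathbb Z$. By (\ref{pairs}) their sum over the pairs inside the discs is $O(m)$, and so $r_1p$ also contributes $O(m)$.

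Thus $\ell(F(\nu))=O(m)$. Since (\ref{dual}) fails with $K\to\infty$, we must eventually have $m=0$.

\emph{Step 4: the case $m=0$.} Now every $P_j$ is a zero of $y-\varepsilon$, and no two of them are inverse. If $\Phi$ is simple, each disc contains one zero, so $|k|+|l|=n$. By Step~2 this requires $\varepsilon_0=0$ and $|k|=n$, and then $\varepsilon=0$ by (\ref{keps}). But in that case the $P_j$ would be at infinity.

If $\Phi$ is double, half of the $P_j$ equal a point $P'$ and half equal a point $P''$, with $P'P''\to1$. Since $(P'P'')^{n/2}=1$, we eventually have $P'P''=1$, which is excluded on $\cY_\kappa$. This contradiction proves (\ref{dual}).
\end{proof}

\section{A second holomorphic form for $n=6$}\label{appB}

Here $\alpha=\pi$ and $\kappa_0=1/4$. We prove that $W_1$ has $h^{4,0}\ge2$. The function
\[
f=\prod(1+x_j)+\prod(1+z_j)-\prod(1-x_j)-\prod(1-z_j)
\]
is $G$-invariant on $\cV_\kappa$. There $|X|=|Z|=1$, and $|1\pm x|^2/|x|$ and $|1\pm z|^2/|z|$ are $O(\rho)$. So $|f|^2=O(\prod\rho(P_j))$, and $f\Omega$ is holomorphic on $\bar\cV_\kappa$ by Proposition~\ref{p3}.

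If $h^{4,0}$ were $1$, the projections of $\Omega$ and $f\Omega$ to $W_1$ would be algebraic sections of the same line bundle. The ratio $\int_Sf\Omega\big/\int_S\Omega$ would then be an algebraic function of $\kappa$. We show that, as $\kappa\to0$,
\begin{equation}\label{ratio}
\kappa L^3\ \lesssim\ \int_Sf\Omega\Big/\int_S\Omega\ \lesssim\ \kappa L^4,\qquad L=\log(1/\kappa),
\end{equation}
which no algebraic function satisfies. Here $\lesssim$ and $\asymp$ denote bounds up to positive constants.

\emph{The cycle.} For $0<\kappa<\kappa_0$ the continuation of $S$ is
\[
S_\kappa=\Bigl\{p_j,q_j>0,\quad\sum p_j=\sum q_j=\pi,\quad\sin p_j\sin q_j=\kappa\Bigr\}.
\]
Indeed, $\log\sin$ is strictly concave, so this set shrinks to $\bP_0$ as $\kappa\to\kappa_0$, and the real oval $0<p,q<\pi$ of $C_\kappa$ is strictly convex. Two points of the oval with the same slope are equal or antipodal. Antipodal points are excluded by $p_i+p_j<\pi$, and all six points are equal only for $\kappa=\kappa_0$. Hence $S_\kappa$ stays smooth, and $\Omega$ is a volume form on it.

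\emph{The measure.} On the oval put $dm=|\omega|/\kappa=|dp/(\sin p\cos q)|$. Its total mass is $\asymp L$, and each dyadic range of $\sin p$ has mass $O(1)$. For any $i\ne j$ we have on $S_\kappa$
\[
\kappa^{-6}|\Omega|=\frac1{|D_{ij}|}\prod_{k\ne i,j}dm_k,\qquad
D_{ij}=\cos p_i\sin q_i\sin p_j\cos q_j-(i\leftrightarrow j).
\]
We omit the factor $\kappa^{-6}$, which cancels in (\ref{ratio}). Put $\sigma=\max\sin p_j$ and $\sigma'=\max\sin q_j$, so that $\sigma\sigma'=\kappa\max\sin p_j/\min\sin p_j$. We claim that
\begin{equation}\label{size}
\max_{i,j}|D_{ij}|\asymp\sigma\sigma'\asymp f.
\end{equation}

Clearly $|D_{ij}|\le2\sigma\sigma'$. For the lower bound consider a sequence with $\kappa\to0$. If $\sigma\sigma'/\kappa\to\infty$, the indices at which the two maxima are attained give $|D_{ij}|\sim\sigma\sigma'$. Otherwise we may assume that $\sigma\sigma'\asymp\kappa$ and, by symmetry, that $\sigma\to0$. Then one $p_j$, say $p_1$, tends to $\pi$, the others tend to $0$, and $\sin p_2/\sin p_1\to t\in(0,1)$. If $D_{12}/\kappa\to0$, then in the limit $|\cos q_1|=t^2|\cos q_2|$ and $\sin q_1=t\sin q_2$. This contradicts $\cos^2q_1+\sin^2q_1=1$.

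For the second relation in (\ref{size}), note that on $S_\kappa$
\[
\frac f{64}=\sum_\pm\Bigl(\prod\cos\frac{p_j\pm q_j}2+\prod\sin\frac{p_j\pm q_j}2\Bigr).
\]
After expansion only nonnegative terms survive. Each has an even number of factors $\sin(p_j/2)$ and an even number of factors $\sin(q_j/2)$. If $p_1$ is the largest $p_j$, then $\cos(p_1/2)\asymp\sigma$, while $\sin(p_j/2)\le\sigma$ and $\cos(p_j/2)\asymp1$ for $j>1$. The same holds for the $q_j$. So every term is $O(\sigma\sigma')$, and the term without sines is $\asymp\sigma\sigma'$.

\emph{Upper bounds.} Divide $S_\kappa$ according to which $|D_{ij}|$ is largest. Forgetting $P_i$ and $P_j$ is a map of bounded degree. By (\ref{size}) and a summation over dyadic ranges,
\[
\int_Sf\Omega\lesssim L^4,\qquad
\int_S\Omega\lesssim\frac1\kappa\int\frac{\min\sin p_k}{\max\sin p_k}\prod_{k=3}^6dm_k\lesssim\frac L\kappa.
\]

\emph{Lower bounds.} Take $P_3,\dots,P_6$ on the oval with $p_k,q_k\le1/2$, and let $p',q'$ be the sums of their coordinates. For small $\kappa$ the point $\frac12(\pi-p',\pi-q')$ is inside the oval, so it is the midpoint of a chord $P_1P_2$. This completes the four points to a point of $S_\kappa$. Since $|D_{12}|\lesssim f$, we get $\int_Sf\Omega\gtrsim L^4$.

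Now restrict the four points to $p_k,q_k\asymp\sqrt\kappa$, a set of mass $\asymp1$. We have $|\sin p_1-\sin p_2|\le p'$ and $\sin q_1+\sin q_2\ge\sin q'$, and the same with $p$ and $q$ exchanged. These inequalities force $\sigma,\sigma'=O(\sqrt\kappa)$. So $|D_{12}|\lesssim\kappa$ on this set, and $\int_S\Omega\gtrsim1/\kappa$. This proves (\ref{ratio}). \qed

\end{document}
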